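\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{gradedthm}{Graded Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
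\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Varieties with Reflexively Ample Tangent Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Mori's characterisation of projective space, and its orbifold version due to Li and Zhou, to varieties with arbitrary normal singularities:

The high reflexive symmetric powers of the tangent sheaf of a normal complex projective variety are ample if and only if the variety is a finite quotient of a weighted projective space.
\end{abstract}

\maketitle

\section{Introduction}

Write $S^{[m]}\cT_X$ for the double dual of the $m$-th symmetric power of the tangent sheaf. Our aim is the following classification.

\begin{mainthm}
For a normal projective variety $X$ over $\C$ of dimension $n\ge1$, the following are equivalent.
\begin{enumerate}
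\item $S^{[m]}\cT_X$ is ample for all large $m$.
\item For some $m_0\ge1$, the sheaves $S^{[m]}\cT_X$ with $m_0<m\le 2m_0$ are ample.
\item $X$ is a finite quotient of a weighted projective space.
\end{enumerate}
\end{mainthm}

Nothing beyond normality is assumed about the singularities. That they are quotient singularities is part of the conclusion. For manifolds, condition (1) is the hypothesis of Mori's theorem.

\begin{thm*}[\cite{Mori}]
Projective spaces are the only projective manifolds with ample tangent bundle.
\end{thm*}

On a manifold it is enough that the tangent bundle has a nonzero ample subsheaf, by work of Wahl \cite{Wahl}, Andreatta and Wi\'sniewski \cite{AW} and Liu \cite{Liu}. Sieder \cite{Sieder} turned to normal varieties and showed that ampleness of the coherent sheaf $\cT_X$ again forces $X\simeq\mathbb P_n$. Fujino, Jovinelly, Lehmann and Riedl \cite{FJLR} recognise $\mathbb P_n$ among singular varieties by the length of an extremal ray. These conditions exclude every singular example, although weighted projective spaces have ample tangent bundles as orbifolds. The closest earlier result is due to Li and Zhou \cite[Theorem 1.2]{LZ}: an orbifold with ample tangent bundle is a finite quotient of a weighted projective space. They deform orbifold rational curves, and so they need quotient singularities from the start. For such singularities, ampleness of the orbifold tangent bundle implies (1).

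We deduce the Main Theorem from a criterion for quotient singularities, whose hypothesis only involves points of codimension at most one.

\begin{gradedthm}
Let $Y$ be the spectrum of a normal positively graded $\C$-algebra. Suppose that, outside a subset of $Y$ of codimension two, every nonzero covector annihilating the Euler field is a non-zero of some symmetric tensor field of negative weight. Then $Y$ is the quotient of a positively graded affine space by a finite group.
\end{gradedthm}

\subsubsection*{Outline of our proof}
We run a minimal model program on a compactification of the quotient $P$ of an open part of $T^*Y$ by its two scaling actions. Consider the first contraction that affects $P$. The Poisson bracket shows that its fibres come from Lagrangian subvarieties of $T^*Y$. Such a Lagrangian is the graph of $df$ for a function $f$ on a quasi-\'etale cover of $Y$, and $f$ splits off a line. Induction on the dimension finishes the proof.

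The difficulty is that we know nothing about the boundary of $P$, and the algebra of symmetric tensors is not known to be finitely generated. We therefore have to bound the poles of the bracket along the boundary divisors that survive the program. This is Proposition~\ref{prop:poles}, which is proved by a Bochner argument.

The use of a second contraction of a projectivised bundle goes back to Peternell \cite{Pet}, and to \cite{KPSW} in contact geometry. Proposition~\ref{prop:poles} is in the spirit of the semipositivity theorem of Campana and P\u aun \cite{CP}, and it uses a regularisation from Guenancia \cite{Gue}. Lemma~\ref{lem:mean} is a variant of estimates of Guo, Phong and Sturm \cite{GPS} and Guedj and T\^o \cite{GT}. Lemma~\ref{lem:approx} is a form of Trusiani's special Fujita approximations \cite{Tru}. We prove the versions that we need.

\section{Preliminaries}

All varieties are over $\C$. A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties that is \'etale in codimension one.

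\begin{defn}[ample sheaf]
A coherent sheaf $\mathcal E$ on a variety is \emph{ample} if, for each coherent $\mathcal F$, the sheaf $\mathcal F\otimes S^k\mathcal E$ is generated by global sections for $k\gg0$.
\end{defn}

A \emph{finite quotient of a weighted projective space} is a variety $\Proj\C[x_0,\dots,x_n]^\Gamma$, where the $x_i$ have positive weights and $\Gamma$ is a finite group of graded automorphisms.

\begin{defn}[cones and tensors]
A \emph{cone} is a variety $Y=\Spec R$ of positive dimension, where $R=\bigoplus_{w\ge0}R_w$ is normal and $R_0=\C$. We rescale gradings when convenient. A rational function on $T^*Y_\reg$ has \emph{bidegree} $(m,w)$ if it has degree $m$ along the fibres and weight $w$ for the lifted action of $\Gm$. The regular functions of bidegree $(m,w)$ are called \emph{tensors of weight $w$}.
\end{defn}

For example, a derivation that raises weights by $w$ is a tensor of bidegree $(1,w)$. We write $\mu$ for the Euler derivation, which has bidegree $(1,0)$, and $\lambda$ for the Liouville form on $T^*Y_\reg$. The Poisson bracket has bidegree $(-1,0)$. The Hamiltonian field of $\mu$ generates the lifted action, so $\mu$ commutes with all functions of weight zero.

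From birational geometry we need two standard results.

\begin{thm}[{\cite[1.3.3, 1.4.1, 3.9.2]{BCHM}, \cite[3.7]{KM}}]\label{thm:mmp}
Let $(Q,\Delta)$ be a projective $\Q$-factorial klt pair with $\Delta$ rational and $K_Q+\Delta$ not pseudoeffective, and let $A$ be an ample $\Q$-divisor. The $(K_Q+\Delta)$-minimal model program with scaling of $A$ ends with a Mori fibre space. Let $c\colon Q'\to Q''$ be one of its contractions, with extremal ray $\fr$.
\begin{enumerate}
\item For some rational $s>0$, the transform $L$ of $K_Q+\Delta+sA$ on $Q'$ is semiample and trivial on $\fr$. Divisible multiples of $L$ and of $K_Q+\Delta+sA$ have the same sections.
\item A $\Q$-divisor that is trivial on $\fr$ is $\Q$-linearly equivalent to a pull-back from $Q''$.
\item If $c$ is birational and a Cartier divisor $J$ is negative on $\fr$, then $\bigoplus_{k\ge0}c_*\cO(kJ)$ is finitely generated.
\end{enumerate}
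\end{thm}

\begin{thm}[{\cite[2.2.15 and Section 11.2]{Laz}}]\label{thm:laz}
Let $Q$ be a projective manifold of dimension $d$.
\begin{enumerate}
\item For nef $\Q$-divisors $J,J'$ we have $\vol(J-J')\ge J^d-d\,J^{d-1}\cdot J'$.
\item Let $G$ be big, $A$ very ample, and $\mathcal J_j=\mathcal J(\|jG\|)$ the asymptotic multiplier ideal. Then $\cO(K_Q+(d+1)A+jG)\otimes\mathcal J_j$ is globally generated, and all sections of $ljG$ vanish along $\mathcal J_j^l$.
\end{enumerate}
\end{thm}

We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\Delta_\omega=\tr_\omega dd^c$. If a $\Q$-divisor $J$ carries a smooth metric with curvature $\theta_J$, then $|s_J|^2$ denotes the squared norm of its canonical section, so that $dd^c\log|s_J|^2=[J]-\theta_J$.

\begin{thm}[{see \cite{GZ}}]\label{thm:an}
Let $(Q,\omega_0)$ be a compact K\"ahler manifold of dimension $d$.
\begin{enumerate}
\item \emph{(Yau)} Every smooth positive volume form of mass $\int\omega_0^d$ equals $\omega^d$ for a K\"ahler form $\omega$ cohomologous to $\omega_0$.
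\item \emph{(Skoda, Tian)} For a smooth closed real $(1,1)$-form $\theta$ there are $\alpha,C>0$ with $\int e^{-\alpha\varphi}\omega_0^d\le C$ for all $\theta$-psh $\varphi$ with $\sup\varphi=0$.
\item \emph{(Ko\l odziej; Chern, Levine, Nirenberg)} Let $\omega$ range over K\"ahler forms cohomologous to $\omega_0$ with $\omega^d/\omega_0^d$ bounded in $L^p$, where $p>1$. Then $\int|\varphi|\,\omega_0\wedge\omega^{d-1}$ stays bounded for each fixed quasi-psh $\varphi$.
\end{enumerate}
\end{thm}

We also use the Bochner inequality. If $s$ is a holomorphic section of a Hermitian bundle whose mean curvature is at most a function $\rho\ge0$, then $\Delta_\omega\log(1+\|s\|^2)\ge-\rho$.

\begin{lem}\label{lem:mean}
Let $(Q,\omega)$ be compact K\"ahler of dimension $d$ and put $\mathsf m=\omega^d/\int\omega^d$. Let $A\ge1$, and assume $\|\psi\|_{L^{4d}(\mathsf m)}\le A$ for all smooth $\psi$ with $\omega+dd^c\psi>0$ and $\int\psi\,d\mathsf m=0$. There are $\kappa,C>0$, depending only on $d$ and $A$, such that every smooth $v$ with $\Delta_\omega v\ge-d$ and $\mathsf m(v\ge k)<\kappa$ satisfies $v\le k+C$.
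\end{lem}

\begin{proof}
Let $T<\infty$ be the supremum of $\max\psi$ over all $\psi$ as in the statement. Put $\eps_0=1/(5A^4)$ and $\kappa=(\eps_0/2)^d$. Suppose that $\mathsf m(v\ge k)<(\eps/2)^d$ with $\eps\le\eps_0$. By Yau's theorem there is such a $\psi$ with $(\omega+dd^c\psi)^d>(2/\eps)^d\omega^d$ on $\{v\ge k\}$. The inequality of arithmetic and geometric means gives $\Delta_\omega(v+\eps\psi)>0$ on this set. So $v+\eps\psi$ takes its maximum where $v<k$, and $v+\eps\psi\le k+\eps T$ everywhere. Hence
\[
\mathsf m\bigl(v\ge k+\eps T+\sqrt\eps\bigr)\le \mathsf m\bigl(\psi\le-\eps^{-1/2}\bigr)\le(A^4\eps^2)^d<(\eps/4)^d .
\]
Iterating with $\eps=\eps_0,\eps_0/2,\dots$ yields $v\le k+T/2+2$. This applies to $v=\psi$, with $k$ depending only on $d$ and $A$, and gives $T\le 2k+4$.
\end{proof}

\section{Cones with enough tensors of negative weight}

For a cone $Y$ we consider the following condition.
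\begin{itemize}
\item[$(*)$] There is an open set $Y^0\subset Y_\reg$, with complement of codimension at least two in $Y$, such that for every nonzero covector $p$ at a point of $Y^0$ with $\mu(p)=0$ there is a tensor $\sigma$ of negative weight with $\sigma(p)\ne0$.
\end{itemize}
This section proves the Graded Theorem in the following form.

\begin{thm}\label{thm:graded}
If a cone $Y=\Spec R$ of dimension $N$ satisfies $(*)$, then $R\simeq\C[x_1,\dots,x_N]^\Gamma$ as graded algebras, where the $x_i$ have positive rational weights and $\Gamma$ is a finite group of graded automorphisms.
\end{thm}

The inductive step is the next statement.

\begin{prop}\label{prop:split}
Let $Y$ satisfy $(*)$, let $N\ge3$, and assume that $\Gm$ acts freely in codimension one. Then there are a graded quasi-\'etale cover $Y'\to Y$, a function $f$ on $Y'$ of weight $t>0$ and a derivation $\xi$ of $\cO(Y')$ of weight $-t$ with $\xi(f)=1$. Moreover $R_w=0$ for $0<w<t$.
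\end{prop}

We keep these assumptions until the proposition is proved.

\subsection*{The projectivised cotangent bundle}
We may assume that $Y^0$ is invariant and that $\Gm$ acts freely on it. Then $X^0=Y^0/\Gm$ is a smooth open subset of $X=\Proj R$ whose complement has codimension at least two. In particular $X^0$ contains complete curves.

Let $P^+$ be the quotient of $T^*Y^0$, minus its zero section, by $\Gm^2$. It is a $\mathbb P_{N-1}$-bundle over $X^0$ of dimension $d=2N-2$. Functions of bidegree $(m,w)$ are the sections of a line bundle $\cO(m,w)$ on $P^+$, and $\mu$ cuts out a hyperplane subbundle $D$. Contract $(d\lambda)^N$ with the two Euler fields and divide by $\mu^N$. This gives a rational $d$-form $\Omega$ on $P^+$ with divisor $-ND$, which we use to define all canonical divisors.

\begin{lem}\label{lem:atiyah}
A closed subvariety of $P^+$ that is disjoint from $D$ is finite over $X^0$ and has dimension at most $N-2$.
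\end{lem}

\begin{proof}
Its fibres are complete and affine. If it had dimension $N-1$, it would contain a complete curve. Along the normalisation of this curve, the covectors with $\mu=1$ define a holomorphic connection on the pull-back of $\cO_X(1)$. This is impossible, since that bundle has positive degree.
\end{proof}

Let $V\subset P^+$ be the common zero set of the tensors of negative weight. By $(*)$ the lemma applies to its components. Put $P=P^+\setminus V$, so that $D\subset P$. Let $U\subset T^*Y^0$ be the preimage of $P$, and write $\hat S$ for the preimage in $U$ of a subset $S$.

The bundle $\cO(1,k)$ is ample on $P^+$ for large $k$. Multiplying sections of its powers by tensors of negative weight shows that $\cO(D)=\cO(1,0)$ is ample on $P$.

A \emph{model} is a normal projective variety containing $P$ as an open subset. Prime divisors on a model that lie outside $P$ are \emph{boundary divisors}, and we identify them with their valuations. An \emph{extension} of $kD$ is a $\Q$-divisor on a model whose restriction to $P$ is $kD$. For a $\Q$-Cartier divisor $J$ on a model, $J(E)$ is the coefficient of $E$ in a pull-back of $J$. We suppress pull-backs from the notation.

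Embed $P$ by a multiple of $D$ and resolve. This gives a smooth model $Q_0$ with reduced snc boundary $B_0=Q_0\setminus P$ and an ample extension $M_0$ of $D$. For a boundary divisor $E$, let $a(E)$ be its log discrepancy over $Q_0$, and put
\[
|E|=B_0(E)\ge1,\qquad
z(E)=\sup\Bigl\{-\tfrac1m\ord_E(s)\ :\ m\ge1,\ 0\ne s\in H^0(P,mD)\Bigr\}.
\]

The number $z(E)$ is finite. Indeed, $V$ has codimension at least two, so $s=\sigma/\mu^m$ for a tensor $\sigma$ of bidegree $(m,0)$. Choose $k$ with $\cO_X(k)$ invertible and algebraically independent $h_1,\dots,h_N\in R_k$. Let $\xi_i$ be the rational vector fields dual to the $dh_i$. Then $\sigma$ is a form of degree $m$ in the $\xi_i$ with coefficients $c_I\in R_{km}$. So $s$ is a form of degree $m$ in the fixed functions $h_1\xi_i/\mu$. Its coefficients $c_I/h_1^m$ have poles bounded by $m$ times a fixed Cartier divisor on $X$.

We can therefore fix an integral extension $G$ of $D$ on $Q_0$ with $H^0(Q_0,mG)=H^0(P,mD)$ for all $m\ge0$. Every semiample extension $M$ of $D$ satisfies
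\begin{equation}\label{eq:max}
M(E)\le z(E)\le G(E)\qquad\text{for all boundary divisors }E.
\end{equation}

\begin{lem}\label{lem:approx}
There are a constant $C$, smooth models $Q_j\to Q_0$ with snc boundary, and semiample extensions $M_j$ of $D$ on $Q_j$ such that
\begin{enumerate}
\item $M_j(E)\ge z(E)-C|E|/j$ for every boundary divisor $E$,
\item $M_j^d\to\vol(G)>0$,
\item $\sum_E\bigl(a(E)+|E|\bigr)\,M_j^{d-1}\cdot E\to0$, where $E$ runs over the boundary divisors on $Q_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an integral multiple $A$ of $M_0$ such that $A$, $A-B_0$ and $L_0=K_{Q_0}+(d+2)A$ are very ample. Then $L_0$ is an extension of $kD$ for some $k>0$. The ideal $\mathcal J(\|jG\|)$ is trivial on $P$. Let $F_j$ be its divisor on a log resolution $Q_j$, and put
\[
N_j=L_0+jG-F_j,\qquad M_j=N_j/(j+k).
\]
By Theorem~\ref{thm:laz}, both $N_j$ and $N_j-B_0$ are base point free, and $F_j(E)\le j(G(E)-z(E))$. Thus $N_j(E)\ge(j+k)z(E)+(L_0-kG)(E)$. Since $L_0-kG$ is supported on $B_0$, this gives (1). We also have $\vol(N_j)\ge\vol(jG-F_j)=j^d\vol(G)$ and $M_j\le G$, which gives (2).

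Fix an ample $H$ on $Q_0$ with $H+B_0$ and $H-G$ ample. Apply Theorem~\ref{thm:laz}(1) to $M_j+s(H+B_0)$ and $sH$. For rational $0<s\le1$ we obtain
\[
\vol(G)\ge\vol(M_j+sB_0)\ge M_j^d+ds\,M_j^{d-1}\cdot B_0-Cs^2
\]
with $C$ independent of $j$. The first inequality holds because $M_j+sB_0$ is an extension of $D$. By (2), it follows that $M_j^{d-1}\cdot B_0\to0$.

It remains to show that $a(E)\le C|E|$ whenever $M_j^{d-1}\cdot E>0$. Take general sections $s_0,\dots,s_{d-1}$ of $N_j$ and $s_d$ of $N_j-B_0$, viewed as rational functions. The ratios $s_1/s_0,\dots,s_{d-1}/s_0$ restrict to a transcendence basis of $\C(E)$, and $s_d/s_0$ has order $|E|$ along $E$. So the form
\[
s_0^{d+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_d/s_0)=g\,\Omega
\]
has order $|E|-1-(d+1)N_j(E)$ along $E$. It is a section of $K_{Q_j}+(d+1)N_j$, so $g\in H^0(P,mD)$ with $m=(d+1)(j+k)-N$. Now use $\ord_E\Omega=K_{Q_0}(E)+a(E)-1$, $-\ord_Eg\le mz(E)$ and $z(E)\ge M_0(E)$ to get
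\[
a(E)\le|E|+(d+1)(j+k)\bigl(z(E)-M_j(E)\bigr)-(K_{Q_0}+NM_0)(E).
\]
The right side is at most $C|E|$, by (1) and because $K_{Q_0}+NM_0$ is supported on $B_0$.
\end{proof}

\subsection*{The poles of the bracket}
The rule $\tau(df,dg)=\mu\{f,g\}$ for $f,g\in\C(P)$ defines a regular bivector field $\tau$ on $P$ that vanishes along $D$. It is nonzero because $d>N$. For a boundary divisor $E$ put
\[
b(E)=\min\Bigl\{\ord_E\frac{\mu\{f,g\}}{fg}\ :\ f,g\in\C(P)^*\Bigr\}.
\]
This is the order of $\tau$ along $E$ as a logarithmic bivector field.

\begin{prop}\label{prop:poles}
Let $Q\to Q_0$ be a smooth model with reduced snc boundary $B$, let $M$ be an ample extension of $D$ on $Q$, and let $\ell>1$ and $0<\eps<1$ be rational. Assume that the stable base locus of $K_Q+(1-\eps)B+\ell M$ lies in $B$ and does not contain the component $E$ of $B$. Then
\[
b(E)\ge z(E)-\ell\bigl(z(E)-M(E)\bigr)-\eps .
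\]
\end{prop}

\begin{proof}
We construct one K\"ahler metric for each index $j$ of Lemma~\ref{lem:approx}. The constants $c,C>0$ do not depend on $j$.

\emph{Step 1: the metrics.} Fix smooth metrics on $B$, $G$ and $M$, with $\theta_M$ K\"ahler. Choose a multiple $k(K_Q+(1-\eps)B+\ell M)$ whose base locus is the stable one. Let $\mathfrak b$ be its base ideal and $s_1,s_2,\dots$ a basis of its sections. Using the metric on $K_Q$ given by $\theta_M^d$, define a probability measure
\[
dV=\mathrm{const}\cdot\Bigl(\sum|s_i|^2\Bigr)^{1/k}|s_B|^{2\eps-2}\,\theta_M^d .
\]
Its density lies in $L^p$ for some $p>1$. On $P$ it is smooth and positive, with $\Ric(dV)\le\ell\theta_M$.

Let $\tilde Q$ be a smooth model that dominates $Q$ and $Q_j$, makes $\mathfrak b$ invertible and has snc boundary $\sum E_i$. Put $e_i=a(E_i)+|E_i|$. The sum in Lemma~\ref{lem:approx}(3) is the same on $\tilde Q$ as on $Q_j$. Perturb $M_j$ slightly to an ample extension $\tilde M$ of $D$ on $\tilde Q$, so that
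\begin{equation}\label{eq:mass}
M_0-CB_0\le\tilde M\le G,\qquad c\le\tilde M^d\le C,\qquad\sum_i e_i\,\tilde M^{d-1}\cdot E_i\xrightarrow[j\to\infty]{}0 .
\end{equation}
On $\tilde Q$ we have $dV=\prod|s_{E_i}|^{2\alpha_i}dV'$ with $dV'$ smooth and positive, $\alpha_i>-1$ and $|\alpha_i|\le Ce_i$.

On $Q_0$ the divisor of $\tau$ is at least $M_0-CB_0$. Passing to $\tilde Q$ costs at most the relative canonical divisor. So there are rational numbers $0\le\gamma_i\le Ce_i$ such that
\[
\cL=(\ell-1)\tilde M-\ell M+\sum\gamma_iE_i
\]
is an integral divisor and $\tau$ is a holomorphic section of $\bigwedge^2\cT_{\tilde Q}\otimes\cO(\cL)$.

For $\delta>0$, let $dV_\delta$ be the probability measure proportional to $\prod(|s_{E_i}|^2+\delta)^{\alpha_i}dV'$. Let $\omega\in c_1(\tilde M)$ be the K\"ahler form with volume form proportional to $dV_\delta$. Give $\tilde M$ the metric with curvature $\omega$ for which
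\[
\varphi=\log\bigl(|s_G|^2/|s_{\tilde M}|^2\bigr)
\]
has supremum zero. Since $\theta_G+dd^c\varphi=\omega+[G-\tilde M]\ge0$, the function $\varphi$ descends to a $\theta_G$-psh function on $Q$.

If $\psi$ is smooth and $\omega$-psh, then $\varphi+\psi$ is $\theta_G$-psh as well. Theorem~\ref{thm:an}(2) on $Q$ shows that $\psi$, minus a suitable constant, has norm at most $C$ in $L^{4d}(dV)$. Now fix $j$ and a K\"ahler form $\tilde\omega\in c_1(\tilde M)$. Then $\psi$ is a difference of two $\tilde\omega$-psh functions. So after normalisation it is bounded in every $L^q(dV')$, uniformly in $\psi$ and $\delta$. The density of $dV_\delta$ tends to that of $dV$ in $L^p(dV')$ for some $p>1$. Hence, for $\delta$ small in terms of $j$, the form $\omega$ satisfies the hypothesis of Lemma~\ref{lem:mean} with $A$ independent of $j$.

\emph{Step 2: the Bochner inequality.} Give $E_i$ the new metric in which its canonical section has squared norm $|s_{E_i}|^2/(|s_{E_i}|^2+\delta)$. Its curvature satisfies
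\[
\theta_i=\theta_{E_i}+dd^c\log(|s_{E_i}|^2+\delta)\ge-C_j\chi_i\tilde\omega,\qquad\chi_i=\frac{\delta}{|s_{E_i}|^2+\delta},
\]
with $C_j$ independent of $\delta$. Thus $\Theta_i=\theta_i+2C_j\chi_i\tilde\omega$ dominates both $\theta_i$ and $-\theta_i$. Theorem~\ref{thm:an}(3), applied to $\log|s_{E_i}|^2$, shows that $\int\chi_i\,\tilde\omega\wedge\omega^{d-1}\to0$ as $\delta\to0$. Therefore $\int\Theta_i\wedge\omega^{d-1}\to\tilde M^{d-1}\cdot E_i$.

On $P$ we have $\Ric(\omega)=\Ric(dV)-\sum\alpha_i\theta_i$. Hence $\Ric(\omega)\le\ell\theta_M+\sum|\alpha_i|\Theta_i$ on $\tilde Q$. The right side is semipositive, so its trace bounds the sum of any two eigenvalues of $\Ric(\omega)$. The curvature of $\cL$ is $(\ell-1)\omega-\ell\theta_M+\sum\gamma_i\theta_i$. The terms with $\theta_M$ cancel, and $u=\log(1+\|\tau\|^2)$ satisfies
\[
\Delta_\omega u\ge-(\ell-1)d-\rho,\qquad\rho=\sum(|\alpha_i|+\gamma_i)\tr_\omega\Theta_i\ge0 .
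\]
By \eqref{eq:mass} we can choose $\delta=\delta_j$ so small that $\bar\rho=\int\rho\,dV_\delta\to0$ as $j\to\infty$. We also arrange that, locally uniformly on $P\setminus D$,
\begin{equation}\label{eq:norm}
\frac{dV_\delta}{dV}\to1\qquad\text{and}\qquad\frac{\|\tau\|^2}{|\tau|_\omega^2\,|s_{\tilde M}|^{2(\ell-1)}\,|s_M|^{-2\ell}}\to1 .
\end{equation}

\emph{Step 3: a bound in measure.} Solve $\Delta_\omega g=\bar\rho-\rho$. For $y\in\mathbb R$ put $g_y=\min(\max(g-y,0),1)$. Integration by parts gives $\int|\nabla g_y|_\omega^2\,dV_\delta\le C\bar\rho$. We have
\[
|\nabla g_y|_{\theta_M}^2\le|\nabla g_y|_\omega^2\tr_{\theta_M}\omega\qquad\text{and}\qquad\int\omega\wedge\theta_M^{d-1}\le G\cdot M^{d-1}.
\]
By Cauchy--Schwarz, $|\nabla g_y|_{\theta_M}\to0$ in $L^1$ on compact subsets of $P$, uniformly in $y$. The same holds for $-g$. Apply the Poincar\'e inequality on connected relatively compact smooth domains in $P$, taking for $y$ the median. It shows that, after subtracting constants, $g\to0$ in measure on compact subsets of $P$.

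On a compact subset of $P\setminus D$, the quantity $\|\tau\|^2$ is at most a constant times $(\tr_{\theta_M}\omega)^2e^{-(\ell-1)\varphi}$. Both $\tr_{\theta_M}\omega$ and $\varphi$ are bounded in $L^1$. Let $\kappa$ be as in Lemma~\ref{lem:mean}, and take the compact set of $dV$-measure greater than $1-\kappa/2$. Then there is $k_0$ such that $\{u-g\ge k_0\}$ has $dV_\delta$-measure less than $\kappa$ for all large $j$. Since $\Delta_\omega(u-g)\ge-\ell d$ for large $j$, Lemma~\ref{lem:mean} gives
\begin{equation}\label{eq:bound}
u\le C+g .
\end{equation}

\emph{Step 4: the order along $E$.} Take coordinates $x_1,\dots,x_d$ on $Q$ at a general point of $E=\{x_1=0\}$. Let $\omega_{\log}$ be the flat metric in $\log x_1,x_2,\dots,x_d$, and put
\[
P_r=\{r<|x_1|<2r,\ |x_i|<1\text{ for }i\ge2\}.
\]
Constants are now also independent of the small number $r$. As $E$ is not in the base locus, on $P_r$ we have
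\[
dV\ge c\,r^{2\eps}\omega_{\log}^d,\qquad|\tau|_{\omega_{\log}}\ge c\,r^{b(E)},\qquad|s_M|^2\le Cr^{2M(E)} .
\]
By \eqref{eq:max} we have $\theta_G+dd^c\varphi\ge(G(E)-z(E))[E]$. So $\varphi-(G(E)-z(E))\log|s_E|^2$ is quasi-psh with a uniform lower bound on its Hessian. It is bounded in $L^1$, hence bounded above. This gives $|s_{\tilde M}|^2\ge c\,r^{2z(E)}$ on $P_r$.

By Theorem~\ref{thm:an}(2) and Jensen's inequality, the $\omega_{\log}$-average of $|\varphi|$ over a slight enlargement of $P_r$ is at most $C\log(1/r)$. Integrate $\omega=\theta_G+dd^c\varphi$ against a cut-off function in the logarithmic coordinates. We find that $\tr_{\omega_{\log}}\omega\le C\log(1/r)$ on at least half of $P_r$.

For fixed $r$ and large $j$, this half contains a point with $g\le1$. At that point the eigenvalues of $\omega$ relative to $\omega_{\log}$ are at most $C\log(1/r)$, and their product is at least $c\,r^{2\eps}$. So the product of any two of them is at least $c\,r^{2\eps}\log(1/r)^{2-d}$. With \eqref{eq:norm} and \eqref{eq:bound} we get
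\[
C\ge\|\tau\|^2\ge c\,r^{2\left(b(E)+\eps+(\ell-1)z(E)-\ell M(E)\right)}\log(1/r)^{2-d}.
\]
Letting $r\to0$ shows that the exponent of $r$ is nonnegative.
\end{proof}

\subsection*{The second contraction}

\begin{lem}\label{lem:ray}
There are a $\Q$-factorial model $Q'$ and a contraction $c\colon Q'\to Q''$ as in Theorem~\ref{thm:mmp}, with ray $\fr$, that have the following properties.
\begin{enumerate}
\item The exceptional locus of $c$ meets $P$. For a fibration we mean by this locus all of $Q'$.
\item The extension $D'=\overline D+\sum b(E)E$, summed over the boundary divisors on $Q'$, is positive on $\fr$.
\item Some base point free Cartier divisor $L'$ is trivial on $\fr$ and restricts to $\cO(m,-mt)$ on $P$, with $m,t>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an integer $\ell>1$ such that $K_{Q_0}+(\ell-1)M_0$ is ample. Then choose a rational $0<\eps<1$ such that $M_0-(\ell+1)\eps B_0$ and $K_{Q_0}+(\ell-1)(M_0-\eps B_0)$ are ample. By Lemma~\ref{lem:approx} and a small perturbation, there is a smooth model $Q\to Q_0$ with snc boundary $B$ and an ample extension $M$ of $D$ such that
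\[
M(E)\ge z(E)-\eps|E|\qquad\text{for all components $E$ of $B$.}
\]
In particular $M\ge M_0-\eps B_0$.

Let $H$ be a divisor on $Q_0$ that restricts to $\cO(0,1)$. Choose a rational $t_0>0$ so small that $M+yH$ is ample for $|y|\le\ell t_0$, and that $A_0=M_0-\eps B_0-t_0H$ and $K_{Q_0}+(\ell-1)A_0$ are ample. Put $A=M-t_0H$ and $\Delta=(1-\eps)B$.

The divisor $K_Q+\Delta$ is negative on the lines in the general fibres of $P\to X^0$, so it is not pseudoeffective. Run its minimal model program with scaling of $A$, and let $c\colon Q'\to Q''$ be the first contraction whose exceptional locus meets $P$. Then $Q'$ is a model, and $\fr$ contains a curve $C$ meeting $P$. Let $s$ and $L$ be as in Theorem~\ref{thm:mmp}. On $P$, the divisor $L$ has bidegree $(s-N,-st_0)$. Its multiples have nonzero sections and $R$ has no elements of negative weight, so $s>N$. This proves (3).

The following observation is used twice. Pull back an ample $\Q$-divisor from $Q_0$ to $Q$, push it to $Q'$, and add an effective combination of boundary divisors. The result is positive on $C$. Indeed, the ample divisor has an effective representative that passes through a point of $C\cap P$ without containing $C$.

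Since $K_Q+\Delta+sA\ge K_{Q_0}+sA_0$ and $L\cdot C=0$, the observation shows that $s<\ell-1$. Hence the second summand in
\[
K_Q+\Delta+\ell M=(K_Q+\Delta+sA)+\bigl((\ell-s)M+st_0H\bigr)
\]
is ample. As $L$ is semiample, the stable base locus of the first summand misses $P$ and contains no boundary divisor $E$ that survives on $Q'$. For such $E$, Proposition~\ref{prop:poles} gives
\[
b(E)\ge z(E)-\ell\eps|E|-\eps\ge\bigl(M_0-(\ell+1)\eps B_0\bigr)(E).
\]
Now (2) follows from the observation.
\end{proof}

Let $Z$ be a component of the exceptional locus of $c$ that meets $P$, and let $x\in Z\cap P$ be general. Let $\Phi=c^{-1}(c(x))$, let $F$ be the component of $\Phi$ through $x$, and put $F^0=F\cap P$.

By Lemma~\ref{lem:ray}(3), $F^0$ contains no complete curve lying in a fibre of $P\to X^0$. If $F^0$ dominates $X^0$, its general fibres avoid $V$, so they are complete and therefore finite. Otherwise we use that all its fibres meet $D$ in finite sets, so they have dimension at most one. In both cases
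\begin{equation}\label{eq:dimF}
\dim F\le N-1 .
\end{equation}

For a bihomogeneous rational function $f$ on $U$, let $D_f$ be the closure in $Q'$ of its divisor on $P$. Put $\Lambda=\Z\times0$ if $\Phi$ meets a boundary divisor, and $\Lambda=\Z^2$ otherwise. Let $\mathcal G$ be the group of those $f$ with bidegree in $\Lambda$ for which $D_f$ misses $\Phi$. For a point $u\in U$ over $x$, let $I_u\subset T_u^*U$ be spanned by the conormal space of $\hat Z$ and the $d\log g$ with $g\in\mathcal G$.

\begin{lem}\label{lem:iso}
The space $I_u$ is isotropic for the Poisson bivector.
\end{lem}

\begin{proof}
Let $f,g$ have bidegree in $\Lambda$, with $D_f$ and $D_g$ effective near $\Phi$. Then near $\Phi$
\begin{equation}\label{eq:beta}
\beta(f,g)=\frac{\mu\{f,g\}}{fg}\in\C(P)\quad\text{is a section of}\quad D_f+D_g-D'.
\end{equation}
On $P$ this holds because the bracket is regular on $U$. Boundary divisors matter only if $\Lambda=\Z\times0$. In that case, dividing $f$ and $g$ by powers of $\mu$ moves them into $\C(P)$ without changing $\beta(f,g)$. So $\ord_E\beta(f,g)\ge b(E)$, as required.

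For $g,g'\in\mathcal G$, the function $\beta(g,g')$ is thus a section of $-D'$ over the preimage of a neighbourhood of $c(x)$. As $D'$ is positive on $\fr$, the bracket $\{g,g'\}$ vanishes along $\hat Z$. This settles the case $Z=Q'$.

Now let $c$ be birational. By Theorem~\ref{thm:mmp}(3) there is $k>0$ such that $kD'$ is Cartier and $\bigoplus_l c_*\cO(-lkD')$ is generated in degree one. Over an affine neighbourhood of $c(x)$, the sections of $-kD'$ are regular functions $f$ of bidegree $(-k,0)$ on an open part of $U$. They generate an ideal $\mathfrak a$ whose zero set is the preimage of the exceptional locus. For such $f,f'$ and $g\in\mathcal G$, \eqref{eq:beta} shows that $\{f,f'\}$ is a section of $-(2k+1)D'$, and that $\{f,g\}/g$ is a section of $-(k+1)D'$. Hence, at the generic point of $\hat Z$,
\begin{equation}\label{eq:ideal}
\{f,f'\}^k\in\mathfrak a^{2k+1},\qquad\bigl(\{f,g\}/g\bigr)^k\in\mathfrak a^{k+1}.
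\end{equation}

Let $r$ be the codimension of $\hat Z$. Let $\nu$ be the valuation of a divisor over the generic point of $\hat Z$ on the normalised blow-up of $\mathfrak a$, with valuation ring $(\cO_\nu,\mathfrak m_\nu)$. Normalisation is finite, so we can choose generators $f_1,\dots,f_r$ as above with $\nu(f_i)=\nu(\mathfrak a)>0$, such that the residues of $f_2/f_1,\dots,f_r/f_1$ are algebraically independent over $\C(\hat Z)$. Let $y_1,\dots,y_{2N-r}$ be local functions that restrict to a transcendence basis of $\C(\hat Z)$. Then the $d\log f_i$ and the $dy_j$ form a basis of the logarithmic differentials of $\cO_\nu$.

If $h$ vanishes on $\hat Z$, then $dh=h\,d\log h$ gives
\[
dh-\sum b_j\,dy_j=\sum a_i\,d\log f_i\qquad\text{with }a_i,b_j\in\mathfrak m_\nu .
\]
The left side lies in $\Omega^1_U\otimes\cO_\nu$ and is congruent to $dh$ modulo $\mathfrak m_\nu$. Let $h'$ be a second such function, with coefficients $a_i'$. The Poisson bivector is regular on $U$, so modulo $\mathfrak m_\nu$ we have
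\[
\{h,h'\}\equiv\sum a_ia'_j\frac{\{f_i,f_j\}}{f_if_j}\equiv0,\qquad
\frac{\{h,g\}}{g}\equiv\sum a_i\frac{\{f_i,g\}}{f_ig}\equiv0,
\]
by \eqref{eq:ideal}. Thus $\{h,h'\}$ and $\{h,g\}$ vanish along $\hat Z$.
\end{proof}

\begin{lem}\label{lem:lagrange}
Let $\Sigma=H^0(Q',L')$, viewed as a space of tensors of bidegree $(m,-mt)$. There is a closed Lagrangian subvariety $W\subset T^*Y^0$ on which all elements of $\Sigma$ are constant and some $\sigma\in\Sigma$ is nonzero. It is invariant under the subtorus $T_0\subset\Gm^2$ that acts on bidegree $(m',w')$ with weight $w'+tm'$.
\end{lem}

\begin{proof}
The group $\mathcal G$ contains the units of $\cO_{Q'',c(x)}$. So $I_u$ contains the conormal space of $\hat F$, which has dimension at least $N-1$ by \eqref{eq:dimF}. Suppose that $g\in\mathcal G$ has bidegree $(m',w')$ with $m'\ne0$. Then $d\log g$ is not conormal to $\hat F$. Since $\dim I_u\le N$ by Lemma~\ref{lem:iso}, we conclude that
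\begin{equation}\label{eq:lag}
\dim F=N-1,\qquad I_u=N^*_{\hat F,u}\oplus\C\,d\log g\quad\text{is maximal isotropic.}
\end{equation}
This holds for all $u$ over general points of $F$.

Suppose that $\Phi$ meets a boundary divisor $E$. Since $\Phi$ is connected and $x\notin E$, the divisor $E$ is positive on $\fr$. So $\overline D-eE$ is trivial on $\fr$ for some $e\in\Q$. By Theorem~\ref{thm:mmp}(2) there is $g\in\mathcal G$ of bidegree $(m',0)$ with $m'>0$. As $\Lambda=\Z\times0$, all of $I_u$ annihilates the Hamiltonian field of $\mu$. By maximality, $d\mu\in I_u$. So the differential of the invariant function $\mu^{m'}/g$ lies in $I_u$, and hence in $N^*_{\hat F,u}$. This function is therefore constant on $F^0$.

If the constant is nonzero, the closure of $F^0$ in $P^+$ misses $D$, against Lemma~\ref{lem:atiyah}. If it is zero, then $F^0\subset D$ is finite and surjective over $X^0$, and so it contains a complete curve. But $g$ trivialises the ample bundle $\cO(m',0)$ on this curve, which is again impossible.

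Hence $\Lambda=\Z^2$. The system $|L'|$ maps $\Phi$ to a point. So a section $\sigma\in\Sigma$ with $\sigma(u)\ne0$ lies in $\mathcal G$, and all ratios $\sigma'/\sigma$ with $\sigma'\in\Sigma$ are constant on $F$. Let $W$ be a component of $\hat F\cap\{\sigma=\sigma(u)\}$. It is Lagrangian by \eqref{eq:lag}, and it is invariant under $T_0$. It is closed in $T^*Y^0$ because $\sigma$ vanishes outside $U$.
\end{proof}

\subsection*{Splitting off a line}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
The common zero set of $\Sigma$ in $P^+$ is exactly $V$, which does not dominate $X^0$. So for $0\ne h\in R_w$ with $w>0$, some $\sigma'(dh)\in R_{m(w-t)}$ with $\sigma'\in\Sigma$ is nonzero. This shows that $w\ge t$.

Let $e$ be the vector field generating $T_0$. It is tangent to $W$, and it satisfies $\iota_e\lambda=\mu$ and $\mathrm{Lie}_e\lambda=t\lambda$. Since $d\lambda$ vanishes on $W$, Cartan's formula gives
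\[
\lambda|_W=df,\qquad f=\mu/t .
\]

\emph{The map $W\to Y^0$ is finite.} It is affine, so we only need properness. If this fails, there is a meromorphic arc $(y(s),p(s))$, generically in $W_\reg$, such that $y(0)\in Y^0$ and $p$ has a pole at $s=0$. The elements of $\Sigma$ are constant on the arc, so they vanish at the leading coefficient $p_0$ of $p$. Thus $[p_0]\in V$, and $\mu(p_0)\ne0$. It follows that $f$ has a pole of the same order as $p$. But then $df/ds=\langle p,dy/ds\rangle$ cannot have a pole of higher order than $f$, which is absurd.

\emph{The map $W\to Y^0$ is \'etale.} It is surjective because $\dim W=N$. Let $k$ be its degree. Choose a component $\tilde W$ of the $k$-fold fibre product of $W$ over $Y^0$ that dominates $Y^0$ and on which the tautological covectors $p_1,\dots,p_k$ are generically distinct. For $\sigma'\in\Sigma$, the function $\sigma'(p_i-p_j)$ on $\tilde W$ is regular and $T_0$-invariant. The coefficients of its characteristic polynomial over $Y^0$ lie in $R_0=\C$, so it is constant. For $i\ne j$ the constant is nonzero for some $\sigma'$, because $V$ is not dominant. Hence $p_i\ne p_j$ everywhere. So all fibres of $W\to Y^0$ have $k$ points, and as $Y^0$ is normal, the map is \'etale.

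Let $Y'$ be the normalisation of $Y$ in $\C(W)$. It is a quasi-\'etale cover of $Y$ with $\cO(Y')=\cO(W)$. The torus $T_0$ makes it a cone, and $f$ has weight $t$. At a point $(y,p)\in W$, the derivative of $\sigma$ along the fibre is a vector in $T_yY=T_{(y,p)}W$. So
\[
\xi=\frac1{m\sigma}\,\frac{\partial\sigma}{\partial p}
\]
is a regular vector field on $W$, of weight $-t$. Euler's identity gives $\xi(f)=\langle p,\xi\rangle=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graded}]
Condition $(*)$ passes to graded quasi-\'etale covers, since tensors pull back. Moreover, if $\A^1$ has a coordinate $\zeta$ of positive weight, then a cone $Y_1$ satisfies $(*)$ if and only if $Y_1\times\A^1$ does. To pass to the product, use the tensors of $Y_1$ and $\partial_\zeta$. For the converse, set $\partial_\zeta=0$ in a tensor of negative weight and expand in powers of $\zeta$. The coefficients are tensors of negative weight on $Y_1$.

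We show by induction on $N$ that $Y$ has a graded quasi-\'etale cover $\A^N$. For $N=1$ we have $Y=\A^1$. Let $N\ge2$, and rescale the grading so that $\Gm$ acts effectively. Give $\zeta$ a prime weight $q$ that exceeds the weights of a set of generators of $R$. Then $\Gm$ acts freely in codimension one on $Y\times\A^1$, and Proposition~\ref{prop:split} applies to this cone.

By purity, the resulting cover is \'etale over $Y_\reg\times\A^1$. So it has the form $Y'\times\A^1$ for a quasi-\'etale cover $Y'\to Y$. The subring $\cO(Y')$ is graded, being the integral closure of $R$. Since $t<q$, we have $f\in\cO(Y')$.

The rule $h\mapsto\xi(h)|_{\zeta=0}$ defines a derivation $\xi'$ of $\cO(Y')$ with $\xi'(f)=1$. It has negative weight, so it is locally nilpotent. Taylor expansion in $f$ then gives $\cO(Y')=(\ker\xi')[f]$. Thus $Y'=Y_1\times\A^1$, where $Y_1$ is a cone of dimension $N-1$ that satisfies $(*)$. This completes the induction.

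The complement of a closed subset of codimension two in $\A^N$ is simply connected, so the cover $\A^N\to Y$ is Galois. Its finite Galois group is normalised by the connected grading torus, and hence commutes with it.
\end{proof}

\begin{rem*}
It is not enough to require $(*)$ on a dense open set. Give $x,z_1,z_2,y$ the weights $1,2,2,3$, and let $Y=\{xy=z_1z_2\}$. The fields $x\partial_{z_1}+z_2\partial_y$ and $x\partial_{z_2}+z_1\partial_y$ have weight $-1$. Together with the Euler field they span the tangent space wherever $x\ne0$. But $Y$ is not $\Q$-factorial, so it is not a quotient singularity.
\end{rem*}

\section{Projective varieties with reflexively ample tangent sheaves}

It remains to pass from a projective variety to a cone over it.

\begin{lem}\label{lem:cone}
Let $X$ satisfy condition (2) of the Main Theorem, and let $H$ be an ample line bundle on $X$. Then $Y=\Spec\bigoplus_{w\ge0}H^0(X,H^w)$ satisfies $(*)$.
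\end{lem}

\begin{proof}
Let $Y^0$ be the preimage of $X_\reg$, and define $P^+$ and $D$ as before. Let $\mathcal S_m$ be the sheaf on $X$ of tensors of bidegree $(m,0)$. A local trivialisation of $H$ identifies it with $\bigoplus_{i\le m}\mu^{m-i}S^{[i]}\cT_X$. So the subsheaves $\mu^{2m_0-i}\mathcal S_i$ filter $\mathcal S_{2m_0}$ with quotients $S^{[i]}\cT_X$.

Embed $P^+$ in $\mathbb P(\mathcal S_{2m_0})$ by the relative Veronese map, and let $\bar P$ be the normalisation of its closure. The tautological bundle $\cL$ on $\bar P$ is ample over $X$ and extends $\cO(2m_0,0)$. Let $\bar D$ be the zero divisor of its section $\mu^{2m_0}$. For a local section $\sigma$ of $\mathcal S_{m_0}$ we have
\[
(\mu^{m_0}\sigma)^2=\mu^{2m_0}\cdot\sigma^2
\]
as sections of $\cL^2$. So $\mu^{m_0}\mathcal S_{m_0}$ vanishes on the support of $\bar D$.

Let $C\to\bar D$ be a morphism from a smooth complete curve. The surjection from the pull-back of $\mathcal S_{2m_0}$ onto $\cL|_C$ kills $\mu^{m_0}\mathcal S_{m_0}$. It therefore induces a nonzero map from the pull-back of $S^{[i]}\cT_X$ to $\cL|_C$, for some $m_0<i\le2m_0$. Choose $k$ such that $S^k(S^{[i]}\cT_X)\otimes H^{-1}$ is globally generated for all these $i$. Then $k\deg\cL|_C\ge\deg H|_C$. So $\cL^k\otimes H^{-1}$ is nef on $\bar D$. As $\cL$ is ample over $X$, it follows that $\cL|_{\bar D}$ is ample.

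Now consider the exact sequences
\[
0\to\cL^{l-1}\otimes H^{-1}\to\cL^{l}\otimes H^{-1}\to(\cL^{l}\otimes H^{-1})|_{\bar D}\to0 .
\]
By Serre vanishing on $\bar D$, the maps $H^1(\cL^{l-1}\otimes H^{-1})\to H^1(\cL^l\otimes H^{-1})$ are surjective for large $l$, and hence eventually bijective. For such $l$ all sections lift from $\bar D$. So for $l\gg0$ the sections of $\cL^l\otimes H^{-1}$ have no common zero on $\bar D$. They are tensors of weight $-1$, which proves $(*)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Clearly (1) implies (2). By Lemma~\ref{lem:cone} and Theorem~\ref{thm:graded}, (2) implies (3).

Assume (3). After linearising the action, $X=(\A^{n+1}\setminus0)/\tilde\Gamma$, where the linear group $\tilde\Gamma$ is generated by $\Gamma$ and the central grading torus. It contains only finitely many reflections, and they generate a finite normal subgroup. By the Chevalley--Shephard--Todd theorem, the quotient of $\A^{n+1}$ by this subgroup is again a positively graded affine space. So we may assume that $\tilde\Gamma$ acts freely in codimension one.

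Then $X$ is the coarse space of a smooth Deligne--Mumford stack $\mathcal X$ with trivial stabilisers in codimension one, and $S^{[m]}\cT_X$ is the direct image of $S^m\cT_{\mathcal X}$. The bundle $\cT_{\mathcal X}$ is ample. Indeed, by the Euler sequence its pull-back to the finite cover $\mathbb P_n$ is a quotient of a sum of ample line bundles.

Let $H$ be very ample on $X$. Serre vanishing on $\mathbb P(\cT_{\mathcal X})$ gives
\[
H^i\bigl(X,S^{[m]}\cT_X\otimes H^{-1-i}\bigr)=0\qquad\text{for }i>0\text{ and }m\gg0.
\]
By Castelnuovo--Mumford regularity, $S^{[m]}\cT_X\otimes H^{-1}$ is globally generated. Hence $S^{[m]}\cT_X$ is ample.
\end{proof}

When the singularities are isolated, the hypothesis can be read off from the smooth locus.

\begin{cor}
Let $X$ be a normal projective variety with isolated singularities, for example a normal surface. The tangent bundle of $X_\reg$ is ample if and only if $X$ is a finite quotient of a weighted projective space.
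\end{cor}

\begin{proof}
Suppose that $\cT_{X_\reg}$ is ample. For large $m$, the sheaf $S^{[m]}\cT_X\otimes H^{-1}$ is then generated by global sections outside a finite set. In the proof of Lemma~\ref{lem:cone}, ampleness was only used to obtain $k\deg\cL|_C\ge\deg H|_C$. For large $m_0$ this now holds with $k=1$: on curves not contracted in $X$ it follows from generic generation, and on the other curves from the relative ampleness of $\cL$. So $(*)$ holds and Theorem~\ref{thm:graded} applies.

Conversely, let $X$ be a finite quotient of a weighted projective space. The last step of the preceding proof, with $H^{-1}$ replaced by any $H^{-k}$, shows that $S^m\cT_{X_\reg}\otimes H^{-k}$ is globally generated for $m\gg0$. Every coherent sheaf on $X_\reg$ is a quotient of a sum of copies of some $H^{-k}$, so $\cT_{X_\reg}$ is ample.
\end{proof}

\end{document}
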